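# Projections onto one convex cone and three hyperplanes need not converge weakly

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amemiya and Ando proved in 1965 that projections onto finitely many closed subspaces of a Hilbert space, applied in any order, converge weakly. For closed convex sets with a common point, Dye and Reich proved weak convergence when there are at most three sets, and the general case has remained open. We show that it fails for four sets: one closed convex cone and three mutually orthogonal hyperplanes. It also fails for three proximity operators and for greedy approximation with four dictionaries. All three numbers are optimal. The construction can be read through perspective functions, with a separate scale variable for each step.

## 1. Introduction

Let $A_1,\dots,A_K$ be closed convex subsets of a real Hilbert space $H$ with a common point, and let $P_A$ denote the nearest point projection onto $A$. Let $i(n)\in\{1,\dots,K\}$ take every value infinitely often.

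**Problem.** Does the sequence $x_n=P_{A_{i(n)}}x_{n-1}$ always converge weakly?

This nonlinear Amemiya–Ando problem has been studied in [Bru, DR, Ba, DKLR, BK1]. With the normalization $\bigcap A_i=\{0\}$, it is Problem 1 of Borodin and Kopecká [BK1].

### Previous results

Weak convergence is known in the following cases.

- The sets are subspaces (Amemiya and Ando [AA]).
- The order is periodic (Bregman [Bre]) or quasi-periodic (Dye and Reich [DR]).
- There are at most three sets [DR].
- The sets have a common weak internal point, which is a weak form of symmetry [DR].

Borodin and Kopecká [BK1] reproved several of these results and obtained restrictions on the weak cluster points of any counterexample. Bauschke [Ba] proved norm convergence under a regularity assumption.

The known counterexamples with finitely many sets concern only norm convergence. Hundal [Hu] gave one with a cone and a hyperplane; see [BMR] for proximal versions and [BT] for a recent simplification. Paszkiewicz [Pa] gave one with five subspaces, and Kopecká and Müller [KM] gave one with three. All these orbits converge weakly. Weak divergence was known for infinite families of sets [BK2].

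### New results

We answer the problem in the negative. In both theorems $H$ is any infinite-dimensional real Hilbert space.

**Theorem 1.** Let $b_0,b_1,b_2\in H$ be orthonormal and put $L_c=b_c^\perp$. There exist

- a closed convex cone $C$ with $C\cap L_0\cap L_1\cap L_2=\{0\}$,
- a sequence $c(n)\in\{0,1,2\}$ taking each value infinitely often, and
- a nonempty open set $O\subset H$,

such that for every $x_0\in O$ the sequence
$$x_{2n-1}=P_Cx_{2n-2},\qquad x_{2n}=P_{L_{c(n)}}x_{2n-1}$$
does not converge weakly. In fact, the coordinate $\langle x_n,b_0\rangle$ does not converge.

By [DR], the number of sets cannot be reduced. By [AA], neither can the number of sets that are not subspaces.

Recall that $\operatorname{prox}_Fx$ is the minimizer of $F+\frac12\|x-\cdot\|^2$.

**Theorem 2.** There are three Lipschitz sublinear functions $F_0,F_1,F_2:H\to[0,\infty)$ whose only common zero is $0$, and a sequence $c(n)$ taking each value infinitely often, such that
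$$x_n=\operatorname{prox}_{F_{c(n)}}x_{n-1}$$
does not converge weakly for any $x_0$ in some nonempty open set.

For two proximity operators with a common fixed point, weak convergence always holds. We recall the short proof in Section 7. There we also deduce a negative answer to Problem 2 of [BK1], on greedy approximation.

### Method

All congruences are modulo 3, and a *colour* is a residue modulo 3. Subscripts of $b$, $L$, $\kappa$ and $\nu$ are read modulo 3.

In Sections 2–4 we build a bounded sequence $(y_m)$ that does not converge weakly, although
$$\langle y_j-y_{j-1},y_m\rangle>0\qquad\text{whenever } m\ge j,\ m\not\equiv j+1.\tag{1.1}$$
Give the segment $[y_{j-1},y_j]$ the colour $j$. Then (1.1) says that each step has positive inner product with every point of every later segment of its colour.

To force the step from $y_{j-1}$ to $y_j$ we would impose the affine constraint $\langle y_j-y_{j-1},y-y_j\rangle\ge0$. But (1.1) guarantees only that later points satisfy its homogeneous part. We bridge this gap with a scale variable $\eta$, which we view as in Combettes and Müller [CM], who take proximal steps jointly in $y$ and $\eta$, using the perspective of a convex function $\varphi$:
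$$\widetilde\varphi(\eta,y)=\eta\,\varphi(y/\eta)\quad(\eta>0),\qquad \widetilde\varphi(0,y)=(\operatorname{rec}\varphi)(y).$$
In [CM, Theorem 3.1] such a step has the form $(\eta,y)\mapsto(\eta+\gamma\varphi^*(p),\,y-\gamma p)$. Thus $y$ can grow at the expense of $\eta$. Moreover, once $\eta=0$, only the recession function remains.

We give each step its own scale variable and set that variable to zero after use. The affine constraint then relaxes to exactly the inequality supplied by (1.1). This is done in Section 5, where the steps we need are verified directly. Section 6 merges the resulting half-spaces into a single cone.

Some of the auxiliary devices are known. Slow plane rotations and rapidly decreasing heights above a hyperplane come from Hundal's example and its relatives [Hu, Bo]. Curves with a prescribed stationary Gram kernel are used in [BT]. Condition (1.1) is a three-colour relative of the self-contractedness of convex gradient flows [DLS].

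## 2. A kernel that orients the three colours

We regard complex $L^2$ spaces as real Hilbert spaces by taking the real part of the inner product. Let $Z$ be the complex $L^2$ space of the probability density $x^{-1/4}e^{-x}/\Gamma(3/4)$ on $(0,\infty)$. For $k\in\mathbb Z$ and $s\in\mathbb R$, define the unit vector
$$\zeta(k,s)(x)=e^{2\pi \mathrm ik/3}e^{-\mathrm isx}.$$
Then
$$\langle\zeta(k,s),\zeta(l,s')\rangle=\kappa_{k-l}(s-s'),\qquad \kappa_j(\tau)=\operatorname{Re}\big[e^{2\pi \mathrm ij/3}(1+\mathrm i\tau)^{-3/4}\big].$$
As $\tau\to+\infty$, we have $\tau^{3/4}\kappa_j(\tau)\to\cos(2\pi j/3-3\pi/8)$. For $j=-1,0,1$ these limits are $-0.991\ldots$, $0.382\ldots$ and $0.608\ldots$. Fix $\tau_1\ge1$ such that, for all $\tau\ge\tau_1$,
$$\kappa_{-1}(\tau)\le0,\qquad 0.3\le\tau^{3/4}\kappa_0(\tau)\le0.4,\qquad \tau^{3/4}\kappa_1(\tau)\ge0.6.\tag{2.1}$$

Put $p_0=0$ and $p_j=\zeta(j,-\tau_1j)$ for $j\ge1$.

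**Lemma 3.** If $1\le j\le m$ and $m\not\equiv j+1$, then
$$\langle p_j-p_{j-1},p_m\rangle\ge\tfrac15(\tau_1m)^{-3/4}.$$

*Proof.* Put $\tau=\tau_1(m-j)$. The left side equals $\kappa_{j-m}(\tau)-\kappa_{j-m-1}(\tau+\tau_1)$, with the second term absent if $j=1$. If $m=j$, this is at least $1$. Suppose $m>j$. By (2.1), it is at least $0.3\,\tau^{-3/4}$ when $j-m\equiv0$, and at least $(0.6-0.4)\tau^{-3/4}$ when $j-m\equiv1$. ∎

The important feature is that this lower bound decays more slowly than $1/m$.

## 3. A weakly null path

Let $\phi(t)=1/(1+t^2)$. It satisfies
$$\phi(t)\le e^{|t-t'|}\phi(t')\quad(t,t'\in\mathbb R),\qquad \phi(t)\phi(t')\le\phi(t-t')\quad(t,t'\ge0).\tag{3.1}$$
Let $U$ be the complex $L^2$ space of the density $\frac12e^{-|x|}$ on $\mathbb R$. The functions $u(t)(x)=e^{\mathrm itx}$ form a continuous curve of unit vectors with $\langle u(t),u(t')\rangle=\phi(t-t')$.

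For $k\ge1$ set
$$s_k=\log(k+2),\qquad t_k=\log s_k,\qquad \varepsilon_k=\frac{e^{-s_k/2}}{s_k}.$$
Then $s_k>1$, $0<t_1<1$ and $t_k\uparrow\infty$. The $\varepsilon_k$ decrease, $\varepsilon_k^2\le\frac13$, and $\sum\varepsilon_k^2<\infty$. The ratios $\varepsilon_{k-1}/\varepsilon_k$ are at most $2$ and tend to $1$. For $k\ge2$,
$$t_k-t_{k-1}\le\frac1{(k+1)\log(k+1)}\le\frac{2e^{-s_k}}{s_k}\le1.\tag{3.2}$$

Let $E=U\oplus(U\otimes Z)$, with the real Hilbert tensor product, and regard $U$ as a subspace of $E$. Define
$$\hat w_k=u(t_k)\oplus\big(u(t_k)\otimes\varepsilon_k\zeta(k,s_k)\big).$$
Write $\phi_{kl}=\phi(t_k-t_l)$ and $V_{kl}=\varepsilon_k\varepsilon_l\kappa_{k-l}(s_k-s_l)$. Then
$$G_{kl}:=\langle\hat w_k,\hat w_l\rangle=\phi_{kl}(1+V_{kl}),\qquad \tfrac12\phi_{kl}\le G_{kl}\le2\phi_{kl}.\tag{3.3}$$

**Lemma 4.** There is a constant $B>0$ such that
$$G_{kl}-G_{k-1,l}\ge-B\varepsilon_k^2\phi_{kl}$$
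whenever $k\ge2$, $l\ge1$, and either $l\ge k$ or $l\not\equiv k+1$.

*Proof.* Put $\tau=s_k-s_l$, $\tau_+=\max(\tau,0)$ and $\tau'=s_{k-1}-s_l\in[\tau-1,\tau]$.

If $l\ge k$, then $\phi_{k-1,l}\le\phi_{kl}$. If $l<k$, then $t_k-t_l=\log(1+\tau/s_l)\le\tau/s_l$, and (3.2) gives
$$\frac{\phi_{k-1,l}}{\phi_{kl}}-1\le2(t_k-t_{k-1})(t_k-t_l)\le\frac{4\tau e^{-s_k}}{s_ks_l}=4\tau e^{-\tau/2}\varepsilon_k\varepsilon_l.$$
Since $0\le1+V_{k-1,l}\le2$, in both cases
$$\frac{G_{kl}-G_{k-1,l}}{\phi_{kl}}=V_{kl}-V_{k-1,l}-\Big(\frac{\phi_{k-1,l}}{\phi_{kl}}-1\Big)(1+V_{k-1,l})\ge\varepsilon_k\varepsilon_l\,\Theta,$$
where
$$\Theta=\kappa_{k-l}(\tau)-\frac{\varepsilon_{k-1}}{\varepsilon_k}\kappa_{k-l-1}(\tau')-8\tau_+e^{-\tau/2}\ge-9.$$

Suppose $\tau$ is large. Then $l<k$, so by hypothesis $k-l\equiv0$ or $1$. Also $k+2\ge e^\tau$, so $\varepsilon_{k-1}/\varepsilon_k$ is close to $1$. Hence (2.1) gives an absolute constant $\tau_0>0$ such that
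$$\Theta\ge0.1\,\tau^{-3/4}-8\tau e^{-\tau/2}\ge0\qquad\text{when }\tau>\tau_0.$$
When $\tau\le\tau_0$, we have $\varepsilon_l/\varepsilon_k=e^{\tau/2}s_k/s_l\le(1+\tau_0)e^{\tau_0/2}$. So $B=9(1+\tau_0)e^{\tau_0/2}$ works. ∎

We now absorb this summable error by rescaling. Put
$$\rho_1=1,\qquad\rho_k=\rho_{k-1}\big(1+2(B+1)\varepsilon_k^2\big),\qquad \rho=\lim\rho_k<\infty.$$
Set $w_0=0$ and $\gamma_0=0$, and for $k\ge1$ set
$$w_k=\rho_k\hat w_k,\qquad d_k=w_k-w_{k-1},\qquad\gamma_k=\varepsilon_{k+1}^2\phi(t_{k+1}).$$
Note that $0<\gamma_k\le\phi(t_k)\le1$ for $k\ge1$.

**Lemma 5.** The sequence $(w_k)$ is bounded and tends weakly to $0$. For $k\ge1$ and $l\ge0$,
$$\langle d_k,w_l\rangle\ge\gamma_{k-1}\gamma_l\qquad\text{if } l\ge k\text{ or }l\not\equiv k+1.\tag{3.4}$$

*Proof.* By (3.3), the sequence is bounded and $\langle w_k,w_l\rangle\to0$ as $k\to\infty$ for each $l$. This gives weak convergence to $0$.

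Inequality (3.4) is clear if $k=1$ or $l=0$. Otherwise, Lemma 4, (3.3) and (3.1) give
$$\begin{aligned}\langle d_k,w_l\rangle&=\rho_{k-1}\rho_l\big(G_{kl}-G_{k-1,l}+2(B+1)\varepsilon_k^2G_{kl}\big)\\&\ge\varepsilon_k^2\phi_{kl}\ge\varepsilon_k^2\phi(t_k)\phi(t_l)\ge\gamma_{k-1}\gamma_l.\qquad∎\end{aligned}$$

We also need a way to return from this path to a neighbourhood of the origin. For $x,x'\in E$, write $x\preceq x'$ if $\langle x'-x,w_l\rangle\ge0$ for all $l$. Call $x$ *tame* if $x\preceq\mu w_1$ for some $\mu>0$.

The tame vectors form a convex cone. For $l\ge1$ we have $\langle u(t),w_l\rangle=\rho_l\phi(t-t_l)$. So by (3.1) and (3.3), this cone contains every $w_k$, every $u(t)$, and every average of $u$ over a bounded interval. Put
$$[x]=\|x\|+\sum_{k\ge1}|\langle d_k,x\rangle|\in[0,\infty].$$

**Lemma 6.** Let $x$ be tame and let $\epsilon>0$. There are a tame vector $Q$ and vectors $\nu_0,\nu_1,\nu_2\in E$ such that:

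1. $Q=x+\nu_0+\nu_1+\nu_2$;
2. $[Q]+\sum_c|\langle\nu_c,Q\rangle|\le\epsilon$;
3. $\langle\nu_c,w_l\rangle\ge\gamma_l$ for all $l\not\equiv c+1$, and also for all sufficiently large $l$.

*Proof.* Fix $\mu>0$ with $x+3u(0)\preceq\mu w_1$. For $t\ge1$, let $k(t)$ be the index with $t_{k(t)}\le t<t_{k(t)+1}$. For $S\ge1$ put
$$U_S=\frac1S\int_S^{2S}u(t)\,dt,\qquad W_S=\frac1S\int_S^{2S}w_{k(t)}\,dt.$$
By (3.1)–(3.3), $w_{k(t)}\preceq6\rho\,u(t)$, and so $W_S\preceq6\rho\,U_S$. Also, $W_S$ is a finite convex combination of vectors $w_k$ with $k\ge1$. Hence
$$W_S-w_1=\sum_{k\ge2}\alpha_kd_k,\qquad0\le\alpha_k\le1,$$
with only finitely many nonzero terms. Define
$$Q=6\rho\mu\,U_S,\qquad a=(\mu w_1-x)+\mu(6\rho\,U_S-W_S),\qquad\nu_c=\frac a3+\mu\sum_{k\equiv c}\alpha_kd_k.$$
Then $Q$ is tame and (1) holds. We have $\langle a,w_l\rangle\ge3\langle u(0),w_l\rangle\ge3\gamma_l$ for all $l$. Together with (3.4), this gives (3).

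For (2), consider
$$\psi(s)=\langle U_S,u(s)\rangle=\frac1S\int_S^{2S}\phi(t-s)\,dt.$$
This function takes values in $(0,\pi/S]$. It increases for $s\le3S/2$ and decreases afterwards. Thus $\|U_S\|^2\le\pi/S$, and $\psi$ has total variation at most $2\pi/S$. Since $\langle w_k,U_S\rangle=\rho_k\psi(t_k)$ for $k\ge1$,
$$\sum_{k\ge1}|\langle d_k,U_S\rangle|\le\frac\pi S+(\rho-1)\frac\pi S+\rho\frac{2\pi}S.$$
Therefore $[Q]\to0$ as $S\to\infty$. Finally, $\sum_c|\langle\nu_c,Q\rangle|\le(\|a\|+\mu)[Q]$, and $\|a\|$ is bounded independently of $S$. So (2) holds for large $S$. ∎

## 4. A recurrent three-colour sequence

**Proposition 7.** There are a separable Hilbert space $Y$, orthonormal vectors $b_0,b_1,b_2\in Y$, and a bounded sequence $(y_m)_{m\ge0}$ in $Y$ with the following properties.

**(a)** $y_0=0$, $\liminf\|y_m\|=0$, and $\limsup\langle y_m,b_0\rangle>0$.

**(b)** $\langle b_c,y_m\rangle\ge0$, with equality if $m\not\equiv c+1$.

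**(c)** For each $j\ge1$ there is $\Lambda_j\ge0$ such that
$$\langle y_j-y_{j-1}+\Lambda_jb_j,\;y_m\rangle>0\qquad\text{for all }m\ge j.$$

Properties (b) and (c) imply (1.1). The additional information in (c) is what allows us to use only one cone.

*Proof.* Work in
$$Y=E\oplus\Big(\bigoplus_{n\ge1}Z_n\Big)\oplus\mathbb R^3\oplus\ell^2.$$
Here $Z_n$ is a copy of $Z$, containing copies $p_i^{(n)}$ of the vectors $p_i$, and $b_0,b_1,b_2$ is the standard basis of $\mathbb R^3$. We shall set
$$y_m=z_m+h_mb_{m-1}+q_m,\tag{4.1}$$
where $z_m\in E\oplus\bigoplus Z_n$, $h_m\in[0,1]$ and $q_m\in\ell^2$. Then (b) holds automatically. Write $\Delta_j=z_j-z_{j-1}$ for $j\ge1$.

**Step 1: construction of $z_m$ and $h_m$.** Round $n$ consists of the indices $m_n\le m<m_{n+1}$. It starts with $m_n\equiv0$ and with a tame vector $z_{m_n}=Q_n$ of norm at most $1$. Initially $m_1=0$ and $Q_1=0$.

*Outward leg.* Since $w_k\rightharpoonup0$, we can choose $T=T_n\ge n$, with $T\equiv0$, such that
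$$\sum_{j\le m_n}|\langle\Delta_j,w_T\rangle|\le4^{-n}.\tag{4.2}$$
Put $k_n=m_n+T$ and
$$z_{m_n+l}=Q_n+w_l\qquad(0\le l\le T).$$

*Return leg.* Apply Lemma 6 to $x=Q_n+w_T$. Taking $\epsilon$ small enough, we obtain $Q_{n+1}$ and $\nu_0,\nu_1,\nu_2$ with
$$[Q_{n+1}]+\sum_c|\langle\nu_c,Q_{n+1}\rangle|+\sum_{j\le k_n}|\langle\Delta_j,Q_{n+1}\rangle|\le4^{-n-1}.\tag{4.3}$$
Let $M=M_n=\sum_c\|\nu_c\|$. Choose an integer $N=N_n\ge\max(M,1/\gamma_T)$ so large that
$$\frac1N\sum_{j\le k_n}\big(M\|\Delta_j\|+1\big)\le4^{-n},\qquad \frac{M(\|x\|+2)+1}N\le\frac15(3\tau_1N)^{-3/4}.\tag{4.4}$$
Define $v_0=x$ and $v_i=v_{i-1}+\nu_i/N$ for $1\le i\le3N$. Then $v_{3N}=Q_{n+1}$, and each $v_i$ is within $M/N$ of the segment $[x,Q_{n+1}]$. In particular $\|v_i\|\le\|x\|+2$. Put $m_{n+1}=k_n+3N$ and
$$z_{k_n+i}=v_i+p_i^{(n)}\quad(1\le i<3N),\qquad z_{m_{n+1}}=Q_{n+1}.$$

Finally, put
$$h_{m_n+l}=\gamma_l\quad(0\le l<T),\qquad h_m=1/N\quad(k_n\le m<m_{n+1}).$$
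The sequence $(z_m)$ is bounded, and $h_{m_n+l}\le\gamma_l$ for $0\le l\le T$.

For each $j\ge1$ there is an integer $l_j$ such that
$$\langle\Delta_j,w_l\rangle\ge h_{j-1}\gamma_l\qquad\text{if } l\not\equiv j+1,\ \text{or }l\ge l_j,\ \text{or }l=0.\tag{4.5}$$
For $m_n<j\le k_n$ this is (3.4). For $k_n<j\le m_{n+1}$, the $E$-component of $\Delta_j$ is $\nu_j/N$ and $h_{j-1}=1/N$, so it follows from Lemma 6(3).

**Step 2: the errors are summable.** For $1\le j\le k_n$ define
$$\sigma_{j,n}=|\langle\Delta_j,Q_n\rangle|+|\langle\Delta_j,Q_{n+1}\rangle|+\frac{M_n\|\Delta_j\|+1}{N_n}+\mathbf 1_{\{j\le m_n\}}|\langle\Delta_j,w_{T_n}\rangle|,$$
and put $\sigma_{j,n}=0$ for $j>k_n$. Then
$$\sum_j\sigma_{j,n}\le4\cdot4^{-n}.\tag{4.6}$$
Indeed, the last three terms are controlled by (4.3), (4.4) and (4.2). The first term vanishes if $n=1$. If $n>1$, split its sum into the ranges $j\le k_{n-1}$, $k_{n-1}<j\le m_n$ and $m_n<j\le k_n$. These three sums are bounded by the third, second and first terms, respectively, of (4.3) for round $n-1$.

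Let $1\le j\le m$, with $m$ in round $n$. Call the pair $(j,m)$ *exceptional* if $m\equiv j+1$ and one of the following holds:

- (E1) $m=m_n+l$ with $1\le l\le T_n$ and $l<l_j$;
- (E2) $j>k_n$.

We claim that every non-exceptional pair satisfies
$$\langle\Delta_j,z_m\rangle-h_{j-1}h_m\ge-\sigma_{j,n}.\tag{4.7}$$

*Case $m\le k_n$.* Here $z_m=Q_n+w_l$ with $l\equiv m$, and $h_m\le\gamma_l$. By (4.5), the left side of (4.7) is at least $\langle\Delta_j,Q_n\rangle\ge-\sigma_{j,n}$.

*Case $j\le k_n<m$.* Here
$$z_m=\theta(Q_n+w_T)+(1-\theta)Q_{n+1}+r+p,$$
where $\theta\in[0,1]$, $\|r\|\le M/N$ and $p\in Z_n$. We have $\Delta_j\perp Z_n$ and $h_{j-1}h_m\le1/N$. If $j>m_n$, then $\langle\Delta_j,w_T\rangle\ge0$ by (3.4). Every remaining term is accounted for in $\sigma_{j,n}$.

*Case $k_n<j\le m$.* Write $j=k_n+i$ and $m=k_n+i'$. Then $1\le i\le i'<3N$, and $i'\not\equiv i+1$ because the pair is not exceptional. The left side of (4.7) equals
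$$\langle p_i-p_{i-1},p_{i'}\rangle+\frac{\langle\nu_i,v_{i'}\rangle}N-\frac1{N^2}.$$
This is nonnegative by Lemma 3 and (4.4). The claim follows.

**Step 3: removing the errors.** Define the $n$th coordinate of $q_m$ by
$$q_m(n)=\begin{cases}2^{-n}(1-2^{-m})+2^{n+1}\sum_{j\le m}\sigma_{j,n},&m<m_{n+1},\\0,&m\ge m_{n+1}.\end{cases}$$
By (4.6), $0\le q_m(n)\le9\cdot2^{-n}$. Hence $q_m\in\ell^2$ and $\|q_m\|\to0$. Also $q_0=0$.

Let $1\le j\le m$, with $m$ in round $n$. The coordinates of $q_m$ below $n$ vanish. In every other coordinate, both $q_m$ and $q_j-q_{j-1}$ are positive. Keeping only the $n$th coordinate gives
$$\langle q_j-q_{j-1},q_m\rangle\ge\big(2^{-n-j}+2^{n+1}\sigma_{j,n}\big)2^{-n-1}>\sigma_{j,n}.$$
The $\mathbb R^3$-components in (4.1) contribute at least $-h_{j-1}h_m$ to $\langle y_j-y_{j-1},y_m\rangle$. So (4.7) shows that $\langle y_j-y_{j-1},y_m\rangle>0$ for every non-exceptional pair.

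Now fix $j$. If $(j,m)$ is exceptional, then $\langle b_j,y_m\rangle=h_m>0$. These numbers $h_m$ take only finitely many values. In case (E2) there are only finitely many $m$. In case (E1), either $h_m=\gamma_l$ with $1\le l<l_j$, or $h_m=1/N_n$ with $n\le T_n<l_j$. Since $(y_m)$ is bounded, a sufficiently large $\Lambda_j$ gives (c).

Finally, $y_0=0$, $y_{m_n}=Q_n+q_{m_n}\to0$ in norm, and $\langle y_{m_n+1},b_0\rangle=\gamma_1>0$. This proves (a). ∎

Properties (a)–(c) are preserved when all $y_m$ are multiplied by the same positive constant. We may therefore assume that $\|y_m\|<1$ for all $m$. We also replace $Y$ by the closed span of the $y_m$ and the $b_c$. Put
$$\delta=\tfrac1{10}\limsup\langle y_m,b_0\rangle>0.$$

## 5. The perspective lift

Let $H=\ell^2\oplus Y$, and let $e_1,e_2,\dots$ be the standard basis of this new copy of $\ell^2$. Write points of $H$ as $x=\sum\eta_ne_n+y$. The coordinate $\eta_n$ is the scale variable of step $n$.

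For a unit vector $f\in Y$ and $|\theta|<\pi/2$, the hinge function $\varphi(y)=\max\{0,\sin\theta-\cos\theta\,\langle f,y\rangle\}$ has perspective
$$\widetilde\varphi(\eta_n,y)=\max\{0,\ \eta_n\sin\theta-\cos\theta\,\langle f,y\rangle\}\qquad(\eta_n\ge0).$$
This is the distance to the half-space with inner normal $-\sin\theta\,e_n+\cos\theta\,f$. When $\eta_n=0$, it vanishes as soon as $\langle f,y\rangle\ge0$, whatever $\theta$ is. Projections onto such half-spaces will carry $y_{n-1}$ to $y_n$.

A *move* is a triple $(\xi,\xi',g)$, where $g$ is a unit vector and $\xi'$ is the projection of $\xi$ onto $\{x:\langle g,x\rangle\ge0\}$. Put
$$r_n=\sqrt{1-\|y_n\|^2},\qquad X_n=r_ne_{n+1}+y_n,$$
so that $X_0=e_1$.

**Proposition 8.** There are moves $(\xi_j,\xi_j',g_j)$, $j\ge1$, with colours $c_j$, each colour occurring infinitely often, such that the following hold. Here $I_j=[\xi_j,\xi_j']$.

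**(M1)** $I_j$ lies in the unit ball. Both $I_j$ and $g_j$ are orthogonal to $b_{c_j}$. For every $c$, $\langle b_c,\cdot\rangle\ge0$ on $I_j$.

**(M2)** $\xi_1=e_1$, the sequence $(X_n)$ is a subsequence of $(\xi_j)$, and $\sum_j\|\xi_j'-\xi_{j+1}\|\le\delta$.

**(M3)** For each $i$ there is $\lambda_i\ge0$ such that
$$\langle g_i+\lambda_ib_{c_i},x\rangle\ge0\qquad\text{for all }j>i,\ x\in I_j.$$
The inequality is strict if $\langle g_i,b_{c_j}\rangle\ne0$.

**(M4)** If $x\perp b_0,b_1,b_2$ and $\langle g_j,x\rangle\ge0$ for all $j$, then $x=0$.

*Proof.* **Rotations.** Let $e,f$ be orthonormal, let $o\perp e,f$ with $\|o\|<1$, and put $\varrho=\sqrt{1-\|o\|^2}$. Let $-\pi/2<\alpha<\beta\le\pi/2$ with $\beta>0$. For an integer $J\ge2$, put $\chi=(\beta-\alpha)/J$ and $\theta_k=\alpha+k\chi$. For $0\le k\le J$ define
$$\omega_k=o+\varrho(\cos\chi)^k(\cos\theta_k\,e+\sin\theta_k\,f),\qquad g(\theta)=-\sin\theta\,e+\cos\theta\,f.$$
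Direct calculation gives
$$\omega_k-\omega_{k-1}=\varrho(\cos\chi)^{k-1}\sin\chi\;g(\theta_k),\qquad\langle g(\theta_i),\omega_k\rangle=\varrho(\cos\chi)^k\sin(\theta_k-\theta_i).\tag{5.1}$$
So $(\omega_0,\omega_0,g(\theta_0))$ and $(\omega_{k-1},\omega_k,g(\theta_k))$, $1\le k\le J$, are moves. We call this list a *rotation*.

By (5.1), $\langle f,\omega_k\rangle$ is nondecreasing in $k$. Since $\beta>0$, we obtain
$$\|\omega_k\|\le1,\qquad0\le\langle e,\omega_k\rangle\le\varrho,\qquad\varrho\sin\alpha\le\langle f,\omega_k\rangle\le\varrho\sin\beta.\tag{5.2}$$
As $J\to\infty$, the endpoint $\omega_J$ tends to the *target* $o+\varrho(\cos\beta\,e+\sin\beta\,f)$.

**The list of moves.** Begin with the trivial move $(e_1,e_1,e_1)$, of colour $0$. Then perform stages $n=1,2,\dots$. Stage $n$ consists of two rotations, and all its moves have colour $n$.

*Transport.* Properties (b) and (c) give $\langle y_n-y_{n-1},y_n\rangle>0$. Let $f_n=(y_n-y_{n-1})/\|y_n-y_{n-1}\|$. Take $e=e_n$ and $f=f_n$, and let $o$ be the common component of $y_{n-1}$ and $y_n$ orthogonal to $f_n$. Define $\alpha,\beta\in(-\pi/2,\pi/2)$ by
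$$\varrho\sin\alpha=\langle f_n,y_{n-1}\rangle,\qquad\varrho\sin\beta=\langle f_n,y_n\rangle>0.$$
This rotation starts at $X_{n-1}$ and has target $r_ne_n+y_n$.

*Handover.* Take $e=e_n$, $f=e_{n+1}$, $o=y_n$, $\alpha=0$ and $\beta=\pi/2$. This rotation starts at $r_ne_n+y_n$ and has target $X_n$.

In both rotations, choose $J$ so that the endpoint is within $2^{-n-1}\delta$ of the target. This gives (M2).

By (5.2), every point of a segment in stage $n$ has the form
$$x=\eta_ne_n+\eta_{n+1}e_{n+1}+y,\qquad\eta_n,\eta_{n+1}\ge0,\quad y\in[y_{n-1},y_n].\tag{5.3}$$
Together with (5.2) and (b), this gives (M1).

**Proof of (M3).** If move $i$ belongs to transport $n$ and has angle $\theta$, put $\lambda_i=\Lambda_n\cos\theta/\|y_n-y_{n-1}\|$. Otherwise put $\lambda_i=0$. Let $j>i$ and $x\in I_j$. Recall that $\langle b_{c_i},x\rangle\ge0$.

1. If $i=1$, then $\langle g_i,x\rangle=\eta_1\ge0$.
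2. If $i$ and $j$ belong to the same rotation, then $\langle g_i,x\rangle\ge0$ by (5.1).
3. Suppose $i$ belongs to handover $n$ and $j$ to a later stage. Then $\eta_n=0$, so $\langle g_i,x\rangle=\eta_{n+1}\cos\theta\ge0$.
4. Suppose $i$ belongs to transport $n$ and $j$ to handover $n$. Then $\langle g_i,x\rangle=-\eta_n\sin\theta+\cos\theta\,\langle f_n,y_n\rangle$ with $0\le\eta_n\le r_n$. This affine function of $\eta_n$ is positive at $0$. At $r_n$ it equals $\varrho\sin(\beta-\theta)\ge0$, where $\varrho$ and $\beta$ are those of the transport. So it is nonnegative.
5. Suppose $i$ belongs to transport $n$ and $j$ to a stage $n'>n$. Then $\eta_n=0$ and $y\in[y_{n'-1},y_{n'}]$. By (c),
$$\langle g_i+\lambda_ib_n,x\rangle=\frac{\cos\theta}{\|y_n-y_{n-1}\|}\,\langle y_n-y_{n-1}+\Lambda_nb_n,\,y\rangle>0.$$

In cases 1–4 we have $\langle g_i,b_{c_j}\rangle=0$, because either $g_i\perp Y$ or $c_i=c_j$. This proves (M3).

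**Proof of (M4).** The first move has normal $e_1$. The normals of handover $n$ include $e_{n+1}$ and $-e_n$. Hence all scale coordinates of $x$ vanish, and $x\in Y$.

The transport normals now give $\langle y_n-y_{n-1},x\rangle\ge0$ for all $n$. Thus $\langle y_n,x\rangle$ is nondecreasing. By (a), it starts at $0$ and has $0$ as a cluster value, so it is identically $0$. The $y_n$ and the $b_c$ span a dense subspace of $Y$, so $x=0$. ∎

## 6. Proofs of the theorems

We first work in the space $H$ of Section 5.

### Choice of weights

Write $\hat g_j=a_jg_j+b_{c_j}$. We choose positive numbers $a_j$ and positive integers $R_j$, in the order $a_1,R_1,a_2,R_2,\dots$, so that:

- **(W1)** $a_j\le\frac14$, $a_j\lambda_j\le1$, and $a_{j+1}\le a_j/2$;
- **(W2)** $\langle\hat g_i,x+sb_{c_j}\rangle\ge0$ for all $i<j$, $x\in I_j$ and $0\le s\le a_j$;
- **(W3)** $R_ja_j\ge1$ and $(1+a_j^2)^{-R_j}\le2^{-j-1}\delta$;
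- **(W4)** $R_j\sqrt{12a_{j+1}}\le2^{-j-1}\delta$.

Only (W2) needs justification. For $i<j$ and $x\in I_j$, (M1), (W1) and (M3) give
$$\langle\hat g_i,x\rangle\ge a_i\langle g_i+\lambda_ib_{c_i},x\rangle\ge0.$$
This suffices if $\langle\hat g_i,b_{c_j}\rangle\ge0$. Otherwise $\langle g_i,b_{c_j}\rangle\ne0$, so by (M3) the function $\langle\hat g_i,\cdot\rangle$ has a positive minimum on the compact segment $I_j$. There are finitely many $i<j$, so (W2) holds once $a_j$ is small enough.

For $x\in I_j$, write $\ell(x)=\max\{0,-\langle g_j,x\rangle\}\le1$. Then $\xi_j'=x+\ell(x)g_j$. Define two maps of $I_j$ into itself:
$$S_jx=x+\frac{a_j^2}{1+a_j^2}\,\ell(x)g_j,\qquad S_j'x=x+\min\{a_j,\ell(x)\}\,g_j.$$

**Lemma 9.** Let $\Phi_j:H\to H$ be nonexpansive maps. Suppose that
$$\|\Phi_jx-S_jx\|^2\le12a_{j+1}\qquad(j\ge1,\ x\in I_j),\tag{6.1}$$
or that the same holds with $S_j'$ in place of $S_j$. If $\|x^{(0)}-e_1\|<\delta$ and $x^{(j)}=\Phi_j^{R_j}x^{(j-1)}$, then $\langle x^{(j)},b_0\rangle$ does not converge.

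*Proof.* By (W3), $R_j$ iterations of $S_j$ or of $S_j'$ take $\xi_j$ to within $2^{-j-1}\delta$ of $\xi_j'$. Since $\Phi_j$ is nonexpansive, replacing these iterations by iterations of $\Phi_j$ changes the result by at most $R_j\sqrt{12a_{j+1}}$. By (W4),
$$\|\Phi_j^{R_j}\xi_j-\xi_j'\|\le2^{-j}\delta.$$
Using nonexpansiveness again,
$$\|x^{(j)}-\xi_{j+1}\|\le\|x^{(j-1)}-\xi_j\|+2^{-j}\delta+\|\xi_j'-\xi_{j+1}\|.$$
By (M2), $\|x^{(j)}-\xi_{j+1}\|\le3\delta$ for all $j$.

The sequence $(\xi_j)$ contains $(X_n)$, and $\langle X_n,b_0\rangle=\langle y_n,b_0\rangle$ has cluster values $0$ and $10\delta$. Therefore
$$\liminf\langle x^{(j)},b_0\rangle\le3\delta<7\delta\le\limsup\langle x^{(j)},b_0\rangle.\qquad∎$$

In both theorems, $O$ is the open ball of radius $\delta$ about $e_1$. The sequence $c(n)$ consists of $c_1$ repeated $R_1$ times, then $c_2$ repeated $R_2$ times, and so on.

### Proof of Theorem 1

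Define the closed convex cone
$$C=\bigcap_{j\ge1}C_j,\qquad C_j=\{x:\langle\hat g_j,x\rangle\ge0\}.$$
By (M4), $C\cap L_0\cap L_1\cap L_2=\{0\}$. It suffices to verify (6.1) for $\Phi_j=P_{L_{c_j}}P_C$.

Let $x\in I_j$ and $p=P_{C_j}x$. Since $x$ and $g_j$ are orthogonal to $b_{c_j}$,
$$p=x+s\hat g_j=S_jx+sb_{c_j},\qquad s=\frac{a_j\ell(x)}{1+a_j^2}\in[0,a_j].$$
In particular $P_{L_{c_j}}p=S_jx$. Also $\|p\|\le1$, $\|x-p\|\le1$, and $\langle b_c,p\rangle\ge0$ for all $c$.

By (W2) and the definition of $p$, we have $p\in C_i$ for all $i\le j$. For $i>j$, we have $\langle\hat g_i,p\rangle\ge-a_i\ge-a_{j+1}$. The vector $b=b_0+b_1+b_2$ satisfies $\langle\hat g_i,b\rangle\ge1-\sqrt3/4\ge\frac12$ for every $i$. Hence
$$p+2a_{j+1}b\in C,\qquad\text{and so}\qquad\|x-P_Cx\|\le\|x-p\|+4a_{j+1}.$$
Because $P_Cx\in C_j$ and $p=P_{C_j}x$,
$$\|P_Cx-p\|^2\le\|x-P_Cx\|^2-\|x-p\|^2\le8a_{j+1}+16a_{j+1}^2\le12a_{j+1}.$$
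Applying $P_{L_{c_j}}$ gives (6.1), and Lemma 9 applies. ∎

### Proof of Theorem 2

Put $\varphi_j(x)=a_j\max\{0,-\langle g_j,x\rangle\}$ and
$$F_c(x)=|\langle b_c,x\rangle|+\sum_{j:\,c_j=c}\varphi_j(x).$$
These functions are nonnegative, sublinear and Lipschitz. By (M4), their only common zero is $0$.

Let $x\in I_j$ and $c=c_j$. Put $p=S_j'x=\operatorname{prox}_{\varphi_j}x$ and $p'=\operatorname{prox}_{F_c}x$. Since $p\in I_j$, we have $\langle b_c,p\rangle=0$. By (M3), $\varphi_i(p)=0$ for every $i<j$ of colour $c$. Since $\|p\|\le1$, it follows that $F_c(p)\le\varphi_j(p)+2a_{j+1}$.

The function $\Psi=\varphi_j+\frac12\|x-\cdot\|^2$ is $1$-strongly convex and is minimized at $p$. Therefore
$$\begin{aligned}\Psi(p)+\tfrac12\|p'-p\|^2\le\Psi(p')&\le F_c(p')+\tfrac12\|x-p'\|^2\\&\le F_c(p)+\tfrac12\|x-p\|^2\le\Psi(p)+2a_{j+1}.\end{aligned}$$
So $\|p'-p\|^2\le4a_{j+1}$, and Lemma 9 applies with $\Phi_j=\operatorname{prox}_{F_{c_j}}$. ∎

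### Arbitrary Hilbert spaces

The space constructed above is separable. It embeds linearly and isometrically in any infinite-dimensional Hilbert space, with $b_0,b_1,b_2$ sent to any prescribed orthonormal triple. Let $H_0$ be its image. Keep $C$ as a subset of $H_0$, and extend the functions by
$$F_c(x+x')=F_c(x)+\|x'\|\qquad(x\in H_0,\ x'\perp H_0).$$
The maps $\Phi_j$ are unchanged on $H_0$ and are nonexpansive on the whole space, so the proof of Lemma 9 still applies. The intersection of the sets and the common zero set of the functions remain $\{0\}$.

## 7. Greedy approximation and sharpness

Let $D_1,\dots,D_K$ be subsets of the unit sphere such that every $v\ne0$ has positive inner product with some element of $\bigcup D_i$. The greedy step for $D_i$ sends $x$ to $x-\langle x,g\rangle g$, where $g\in D_i$ maximizes $\langle x,g\rangle$. It leaves $x$ fixed if the supremum is at most $0$. Positive suprema are assumed to be attained.

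Problem 2 of [BK1] asks whether such steps always tend weakly to $0$ when every dictionary is used infinitely often and consecutive indices differ. The answer is yes for $K\le3$ [BK1].

**Corollary 10.** Problems 1 and 2 of [BK1] have negative answers for every $K\ge4$.

*Proof.* For Problem 1, use the four cones $A_i$ of Theorem 1. If $K>4$, list $L_0$ several times and use the copies in turn. Consecutive indices differ, since projections onto $C$ alternate with projections onto hyperplanes.

For Problem 2, let $D_i$ be the set of unit vectors in the polar cone $A_i^\circ$. The condition on $\bigcup D_i$ is equivalent to $\bigcap A_i=\{0\}$. A positive supremum of $\langle x,\cdot\rangle$ on $D_i$ is attained exactly at $P_{A_i^\circ}x/\|P_{A_i^\circ}x\|$. By Moreau's decomposition, the greedy step is therefore $x-P_{A_i^\circ}x=P_{A_i}x$. So the orbit in Theorem 1 is a greedy orbit. ∎

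Finally, three operators are necessary in Theorem 2. We claim no novelty for the following fact (compare [DR]).

**Proposition 11.** Let $T_1,T_2$ be firmly nonexpansive maps of $H$ with a common fixed point. If $i(n)$ takes both values infinitely often, then $x_n=T_{i(n)}x_{n-1}$ converges weakly.

*Proof.* The distance from $x_n$ to each common fixed point is nonincreasing, and $x_n-x_{n-1}\to0$. Hence $x_n-T_{i(n)}x_n\to0$ and $x_n-T_{i(n+1)}x_n\to0$.

Call $n$ a switching time if $i(n)\ne i(n+1)$. By the demiclosedness principle, every weak cluster point along the switching times is a common fixed point. By Opial's lemma (see [BC] for both results), $x_n$ converges weakly along the switching times to a common fixed point $z$. Let $r=\lim\|x_n-z\|$.

Suppose $x_{n_k}\rightharpoonup w$. After passing to a subsequence and relabelling, assume $i(n_k)=1$, so that $T_1w=w$. Let $m_k\ge n_k$ be the next switching time. Only $T_1$ is applied between these times, so $\|x_{m_k}-w\|^2\le\|x_{n_k}-w\|^2$. Expanding both sides about $z$ and taking limits gives
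$$r^2+\|w-z\|^2\le r^2-\|w-z\|^2.$$
Hence $w=z$. ∎
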